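\documentclass[11pt]{llncs}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[in]{fullpage}

\def\calA{\mathcal{A}}
\def\calD{\mathcal{D}}
\def\calO{\mathcal{O}}
\def\eps{\varepsilon}
\def\iso{\mathrm{iso}}
\def\Ed{\mathsf{E}\mathrm{d}}

\begin{document}

\title{Breaking the Factor $2$ for the $k$-Center Problem in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle
\pagestyle{plain}

\begin{abstract}
Given a set $P$ of $n$ points in the Euclidean plane and an integer $k$, the $k$-center problem asks for $k$ congruent disks of minimum radius that cover $P$. When $k$ is part of the input, the best ratio known to be achievable in polynomial time has been $2$ since 1985. This ratio is optimal in general metrics and in the rectilinear plane, whereas the hardness bound for the Euclidean plane, proved in 1988, is about $1.822$. We show that $2$ is not the right answer in the Euclidean plane: there are an absolute constant $\eps>0$ and a deterministic polynomial-time $(2-\eps)$-approximation algorithm. The algorithm uses at most $k$ centers and makes no assumption on the input. We also give an application to uncertain points.
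\end{abstract}

\section{Introduction}
\label{sec:intro}

A basic task in facility location is to place a limited number of centers so that every demand point is close to one of them. On a tree this can be done exactly and efficiently, even if the demand points are uncertain, as Wang and Zhang~\cite{WZ17} showed. Their method places centers greedily from the leaves upward and relies on the absence of cycles. In the plane, the problem is NP-hard already for certain points~\cite{MS84}, and the approximation schemes discussed in~\cite{WZ17} either use extra centers~\cite{HM85} or assume that $k$ is a constant~\cite{HL17}. This paper asks how well the covering range can be approximated in the plane with neither concession. The question has been open even for unweighted certain points, and that is the case we study.

Let $P$ be a set of $n$ points in the plane, and let $|pq|$ denote Euclidean distance. Given an integer $k$, the {\em $k$-center problem} is to find a set $S$ of at most $k$ points of the plane, called {\em centers}, that minimizes the {\em covering range} $\max_{p\in P}\min_{c\in S}|pc|$. We denote the minimum by $\lambda_{opt}$.

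A simple greedy algorithm achieves covering range $2\lambda_{opt}$~\cite{Go85,HS85}. As far as we know, no polynomial-time algorithm with a smaller constant was known. We give a deterministic polynomial-time algorithm that achieves $(2-\eps)\lambda_{opt}$ for an absolute constant $\eps>0$ (Theorem~\ref{theo:main}). Our $\eps$ is very small and the degree of the polynomial is large. We have not tried to optimize either.

\subsection{Related Work}

The ratio $2$ is due to Gonzalez~\cite{Go85} and to Hochbaum and Shmoys~\cite{HS85}. In general metrics it cannot be improved unless P$=$NP~\cite{HN79}. Feder and Greene~\cite{FG88} proved the same for the $L_1$ and $L_\infty$ planes. For the Euclidean plane they proved hardness for ratios below about $1.822$; see also the survey~\cite{BE97}. Ratios below $2$ were known with running times superpolynomial in $k$~\cite{AP02,BFM22}. If $(1+\delta)k$ centers are allowed, for a fixed $\delta>0$, then the range $\lambda_{opt}$ itself can be achieved in polynomial time~\cite{HM85}.

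On trees, the weighted problem is solvable in $O(n\log n)$ time~\cite{WZ18}. For uncertain points, exact algorithms are known on trees~\cite{WZ17} and, for small $k$, on graphs~\cite{XZ25}. Approximation algorithms for the expected maximum distance appear in~\cite{AJ17,HL17}.

We use two ideas from earlier work. Nagarajan, Schieber, and Shachnai~\cite{NSS13} improved the ratio for the Euclidean $k$-supplier problem from $3$ to $1+\sqrt3$. They observed that a unit disk contains at most two points of a set whose distances exceed $\sqrt3$, so that covering such a set is a matching problem. We also reduce to matching in this way. The second idea is to analyze local search by planar separators, as done by Mustafa and Ray~\cite{MR09} and by Chan and Har-Peled~\cite{CH12}.

\subsection{Our Techniques}

Scale so that $\lambda_{opt}=1$, and fix an optimal cover by unit disks. Separator-based methods waste a small fraction of the centers, and we cannot afford any waste. The larger radius sometimes pays for it. Call an optimal disk {\em removable} if its neighbors can take over its points once they grow to radius $2-\eps$. Where removable disks occur, we save a constant fraction of the disks.

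There may be no removable disk at all, for example on a long, slowly turning chain of points with spacing $2$. Such parts of the input must be handled without loss. Our main step is to divide $P$ into groups, each attached to a point called its {\em site}, with the following property. Every non-removable optimal disk contains at most two sites, and the groups of these sites fit together in a disk of radius $2-\eps$. The groups are computed without knowing the optimal cover. This is possible because a non-removable disk always contains a point that is far from all other optimal disks, and the neighborhood of such a point is recognizably small.

If no disk is removable, a maximum matching on the sites solves the problem. In general, we run a local search on a set of additional disks and cover the remaining groups by matching. The matching graph is planar, so the loss of the local search is a small fraction of the number of additional disks, rather than of $k$. The savings at the removable disks cover this loss.

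Section~\ref{sec:pre} contains notation and geometric facts. Section~\ref{sec:scheme} presents the algorithm and its analysis, assuming the lemma on sites. The sites are constructed in Section~\ref{sec:sites}, and their main property is proved in Section~\ref{sec:correct}. Section~\ref{sec:uncertain} returns to uncertain points.

\section{Preliminaries}
\label{sec:pre}

We work in the real RAM model. The value $\lambda_{opt}$ is the radius of the smallest disk enclosing at most three points of $P$. We may therefore try all $O(n^3)$ possibilities and keep the smallest one for which our algorithm uses at most $k$ disks. The case $\lambda_{opt}=0$ is trivial, so we assume $\lambda_{opt}=1$.

Let $\eta>0$ be a sufficiently small absolute constant, and let $\eps>0$ be sufficiently small in terms of $\eta$. Constants hidden in $O(\cdot)$ are absolute. We set
$$b=1.735,\quad r=1.74,\quad s=1.992,\quad t=2-\eta,\quad R=2-\eps,\quad \rho=0.36.$$
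Disks are closed, and $B(x,a)$ is the disk with center $x$ and radius $a$. Let $N(p,a)=\{q\in P: |pq|<a\}$. A {\em trace} is the intersection of $P$ with a unit disk, and a {\em unit set} is a subset of a trace. There are $O(n^2)$ traces, and they can be listed from the arrangement of the unit circles around the points of $P$. A planar set is {\em coverable} if it lies in a disk of radius $R$.

\begin{lemma}\label{lem:disk}
Let $E$ be a unit disk with center $e$, and let $u\in E$.
\begin{enumerate}
\item[(a)] If $v_1,v_2\in E$ and $|uv_i|\ge 2\cos\alpha_i$ with $0\le\alpha_i\le 30^\circ$, then $|v_1v_2|\le 2\sin(\alpha_1+\alpha_2)$. In particular, the points of $E$ at distance at least $b$, $s$, or $t$ from $u$ form a set of diameter less than $b$, less than $0.356$, or at most $4\sqrt\eta$, respectively.
\item[(b)] Every $v\in E$ is within distance $\sqrt{4-|uv|^2}$ of $2e-u$. If $v,x\in E$, $|uv|\ge s$, and $|xu|\ge1.5$, then $|xv|<1.46$.
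\item[(c)] The set $E\cup B(u,2-\eta/4)$ is coverable.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $e$ as the origin.

(a) The angle $\phi_i$ between $v_i$ and $-u$ is acute and satisfies $|uv_i|^2\le 2+2\cos\phi_i$, so $\phi_i\le2\alpha_i$. With $\theta=2(\alpha_1+\alpha_2)$ and $x_i=|v_i|$, we get $|v_1v_2|^2\le x_1^2+x_2^2-2x_1x_2\cos\theta$. Since $1+x_i\ge 2\cos\alpha_i\ge2\cos\theta$, replacing $x_1$ and then $x_2$ by $1$ does not decrease this expression. The result is $4\sin^2(\alpha_1+\alpha_2)$.

(b) The parallelogram law gives $|u+v|\le h$, where $h=\sqrt{4-|uv|^2}$. If $|uv|\ge s$, then $h<0.18$. Hence $|xu|^2+|xv|^2\le 4-2\langle x,u+v\rangle<4.36$, which gives the second claim.

(c) Move $u$ toward $e$ by $\min\{\eta/8,|ue|\}$ and use the resulting point as the center.
\qed
\end{proof}

\begin{lemma}\label{lem:two}
Let $E,E'$ be unit disks with centers $e,e'$ and a common point $z$. Suppose $Y\subseteq E\cup E'$ is not coverable. Then $|ee'|>2-2\eps$, and every point of $E\cap E'$ is within $O(\sqrt\eps)$ of the midpoint of $ee'$. Moreover, $Y$ has a point within $O(\sqrt\eps)$ of $2e-z$ and a point within $O(\sqrt\eps)$ of $2e'-z$.
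\end{lemma}
\begin{proof}
Let $m$ be the midpoint and $L=|ee'|\le2$. Since $Y\subseteq B(m,1+L/2)$, we have $L>2-2\eps$. Every $x\in E\cap E'$ satisfies $|xm|^2\le1-L^2/4\le2\eps$.

Let $g$ be the point of $E$ farthest from $m$. It is within $O(\sqrt\eps)$ of $2e-z$. Every $x\in E$ satisfies $|xm|^2\le(1+L/2)^2-(L/2)|xg|^2\le4-|xg|^2/2$. If $Y$ had no point within $4\sqrt\eps$ of $g$, then $Y\cap E\subseteq B(m,2-2\eps)$. Moving $m$ by $\eps$ toward $e'$ would then give the center of a disk of radius $R$ containing $Y$. The argument for $E'$ is symmetric.
\qed
\end{proof}

For the analysis, fix a cover $\calO$ of $P$ by the minimum number of unit disks, so $|\calO|\le k$. Consider a disk $D\in\calO$, and call $C=P\cap D$ its {\em cluster}. Clusters may overlap. The points of $P\setminus C$ are {\em foreign} to $C$. For each foreign point we fix a disk of $\calO$ containing it, called its {\em owner}.

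A disk $D'\in\calO\setminus\{D\}$ {\em absorbs} a set $Z\subseteq C$ if $Z\cup D'$ is coverable. In that case $Z$ lies within distance $3$ of the center of $D'$. We call $D$ and $C$ {\em removable} if $C$ can be partitioned into sets that are absorbed by distinct disks of $\calO\setminus\{D\}$. Lemma~\ref{lem:two} immediately gives the following.

\begin{corollary}\label{cor:absorb}
Let a unit disk with center $e$ contain a set $Z\subseteq C$ and a foreign point $g$. If the owner of $g$ does not absorb $Z$, then $|ge|\ge1-O(\sqrt\eps)$, and $Z$ has a point within $O(\sqrt\eps)$ of $2e-g$.
\end{corollary}

\section{The Algorithmic Scheme}
\label{sec:scheme}

The algorithm first computes a set $V\subseteq P$ of {\em sites} and, for each site $a$, a possibly empty set $\Delta(a)\subseteq P$, called its {\em duty}. A cluster $C$ is {\em good} if it contains at most two sites and the union of $C$ with the duties of these sites is coverable. We prove the next lemma in Sections~\ref{sec:sites} and~\ref{sec:correct}.

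\begin{lemma}\label{lem:sites}
In polynomial time, we can compute sites and duties such that
\begin{enumerate}
\item the duties partition $P$, and $\Delta(a)\subseteq N(a,t)$ for every site $a$;
\item any two sites are more than $\rho$ apart;
\item every cluster is good or removable.
\end{enumerate}
\end{lemma}

\subsection{The Site Graph}

Define a graph $G$ on $V$. Two sites $a,a'$ are adjacent if $\Delta(a)\cup\Delta(a')$ is coverable and some unit disk contains $a$, $a'$, and no other site.

The straight-line drawing of $G$ is plane. No edge passes through a third site, by convexity. Two edges with four distinct endpoints are strictly separated by the bisector of the centers of their two unit disks.

Let $\calD$ be a family of $O(n^2)$ disks of radius $R$ such that every coverable subset of $P$ lies in one of them. A set $\calA\subseteq\calD$ {\em serves} a site $a$ if $\Delta(a)$ lies in the union of $\calA$. Let $f(\calA)$ be the minimum number of {\em parts} needed to cover the unserved sites, where a part is a single site or an edge of $G$. This equals the number of unserved sites minus the size of a maximum matching among them, so it can be computed in polynomial time~\cite{Ed65}. The duties of the sites in a part fit in one disk of radius $R$. Thus every $\calA$ yields a cover of $P$ by $|\calA|+f(\calA)$ disks of radius $R$.

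\subsection{The Algorithm}

Let $\kappa=1/1250$, let $\beta$ be a sufficiently large constant, and define
$$\Phi(\calA)=(1+\kappa)|\calA|+f(\calA).$$
Start with $\calA=\emptyset$. While some $\calA'\subseteq\calD$ differs from $\calA$ in at most $\beta$ disks and has $\Phi(\calA')<\Phi(\calA)$, replace $\calA$ by $\calA'$. Finally, output the cover given by $\calA$.

The value $\Phi$ is a nonnegative multiple of $\kappa$ and is initially at most $n$. Hence there are $O(n)$ iterations, and the running time is polynomial.

\subsection{The Number of Centers}

We first turn the removable disks into a saving.

\begin{lemma}\label{lem:saving}
There is a set $\calA^*\subseteq\calD$ with $(1+2\kappa)|\calA^*|+f(\calA^*)\le k$.
\end{lemma}
\begin{proof}
In this proof, the distance between two disks of $\calO$ is the distance between their centers. Let $\calO_1$ and $\calO_2$ consist of the disks within distance $4$ and $8$, respectively, of a removable disk. Let $I$ be a maximal set of removable disks at pairwise distances greater than $8$.

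Every disk of $\calO_2$ is within distance $16$ of a member of $I$. The disks within distance $16$ of a given disk lie in a square of side $34$, which can be covered by $625$ unit disks. By the minimality of $\calO$, we get $|\calO_2|\le625|I|$.

We build $\calA^*$ as follows. Each cluster of $\calO_2\setminus\calO_1$ is good, and we take one disk that contains it and the duties of its sites. For each disk of $\calO_1\setminus I$, we take one disk that contains its cluster and the points, if any, that it absorbs from a member of $I$. This is well defined: the absorbers of a member of $I$ are within distance $4$ of it, so they lie in $\calO_1\setminus I$ and are not used by another member. Thus $\calA^*$ covers all clusters of $\calO_2$, and $|\calA^*|\le|\calO_2|-|I|$.

Consider a site in a disk $D\in\calO_1$. Each point of its duty lies in a disk of $\calO$ within distance $4$ of $D$, and that disk is in $\calO_2$. So $\calA^*$ serves the sites of all clusters of $\calO_2$. Every other cluster is good, so its sites, if any, form a part. Therefore $|\calA^*|+f(\calA^*)\le k-|I|$. Since $2\kappa|\calA^*|\le|I|$, the lemma follows.
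\qed
\end{proof}

From now on, let $\calA^*$ minimize $(1+2\kappa)|\calA^*|+f(\calA^*)$, and let $\calA$ be the final set of the algorithm.

\begin{lemma}\label{lem:local}
$\Phi(\calA)\le\Phi(\calA^*)+\kappa(|\calA|+|\calA^*|)$.
\end{lemma}
\begin{proof}
Let $\sigma=|\calA|+|\calA^*|$. Disks of radius $R$ centered in a unit square lie in a square of side $5$, which four such disks cover. Hence neither $\calA$ nor $\calA^*$ has five disks centered in one unit square.

Partition the sites not served by $\calA$ into $f(\calA)$ parts. These parts and the disks of $\calA$ are the {\em red objects}. Define the {\em blue objects} from $\calA^*$ in the same way; an object occurring in both solutions gets two copies. A disk costs $1+\kappa$ and a part costs $1$. Define a bipartite graph $\Gamma$ between sites and objects. If $\calA$ serves $a$, join $a$ to the red disks that meet $\Delta(a)$. Otherwise join $a$ to its red part. Do the same for blue. A site is at distance less than $4$ from the center of any adjacent disk, so $\Gamma$ has bounded degree.

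We claim that there is a set $W$ of $O(\sigma/\sqrt\beta)$ sites such that each component of $\Gamma-W$ contains at most $\beta$ disks. Draw each edge of $G$ that is a red or blue part as a segment. Draw each disk as a vertex at its center, slightly perturbed into general position, with segments to its adjacent sites. Edges of $G$ do not cross each other. There are $O(\sigma)$ other segments, and each crosses $O(1)$ segments, because lengths, degrees, and the density of vertices are bounded. Placing a vertex at every crossing gives a plane graph.

Mark the disks, the crossings, and the sites adjacent to disks. There are $O(\sigma)$ marked vertices, and every unmarked vertex has degree at most two. Replace each path of unmarked vertices between two marked vertices by an edge, and discard the other unmarked vertices. By the planar separator theorem~\cite{LT80}, we can delete $O(\sigma/\sqrt\beta)$ vertices of this graph so that every remaining component has at most $\beta$ vertices. Let $W$ consist of the sites within distance $4$ of a deleted vertex. A path between two disks in $\Gamma-W$ gives a walk in the drawing that avoids the deleted vertices. This proves the claim.

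Consider a component $H$ of $\Gamma-W$, and let $w(H)$ be the number of sites of $W$ adjacent to it. In the red solution, replace the red objects of $H$ by the blue objects of $H$, and add those $w(H)$ sites as singleton parts. Every other site has all its red neighbors or all its blue neighbors in the new solution, so it is served or belongs to a part. At most $\beta$ disks have changed. By local optimality, the red cost of $H$ is at most its blue cost plus $w(H)$. Summing over $H$ gives $\Phi(\calA)\le\Phi(\calA^*)+O(|W|)$, and the last term is at most $\kappa\sigma$ if $\beta$ is large enough.
\qed
\end{proof}

\begin{theorem}\label{theo:main}
There is an absolute constant $\eps>0$ such that, given $n$ points in the Euclidean plane and any $k$, we can compute at most $k$ centers with covering range at most $(2-\eps)\lambda_{opt}$ in deterministic polynomial time.
\end{theorem}
\begin{proof}
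By Lemmas~\ref{lem:local} and~\ref{lem:saving}, the number of disks in the output is at most
$$\Phi(\calA)-\kappa|\calA|\le\Phi(\calA^*)+\kappa|\calA^*|=(1+2\kappa)|\calA^*|+f(\calA^*)\le k.$$
These disks have radius $2-\eps$ and cover $P$.
\qed
\end{proof}

\section{Computing the Sites}
\label{sec:sites}

\subsection{Candidates and Cores}

A point $u\in P$ is a {\em candidate} if $N(u,r)$ is a unit set. Its {\em level} is the largest $\ell\in\{r,s,t\}$ for which $N(u,\ell)$ is a unit set.

Two points of a unit set form a {\em rigid pair} if the union $U$ of all unit sets containing both is itself a unit set. We call $U$ the {\em span} of the pair. If $u$ is a candidate, then the span of a rigid pair in $N(u,b)$ contains $N(u,b)$. It follows that all rigid pairs in $N(u,b)$ have the same span.

For a candidate $u$ of level $\ell$, define
$$X(u)=\begin{cases}
N(u,\ell) & \text{if $\ell\ge s$,}\\
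U\cap N(u,s) & \text{if $\ell=r$ and $N(u,b)$ contains a rigid pair, with span $U$,}\\
N(u,b) & \text{otherwise.}
\end{cases}$$
In all cases, $X(u)$ is a unit set and $N(u,b)\subseteq X(u)\subseteq N(u,t)$. Fix a unit disk $D_u\supseteq X(u)$ and denote its center by $d_u$.

We will usually make $u$ responsible for $X(u)$. Sometimes this set reaches too far, and a smaller one must be used. A {\em core} is a pair $(m,Z)$, where $m$ is a candidate of level at least $s$ and $Z$ is the intersection of a trace with some set $X(v)$, such that
\begin{enumerate}
\item[(C1)] $N(m,1.5)\subseteq Z$;
\item[(C2)] $Z$ has diameter less than $r$;
\item[(C3)] for every unit set $E\supseteq Z$, the set $E\setminus Z$ has diameter at most $\rho$.
\end{enumerate}
Note that $Z\subseteq N(m,s)\subseteq X(m)$. All cores can be listed in polynomial time.

\subsection{The Three Phases}

Sites are either {\em leaders} or {\em followers}. Each leader receives a {\em territory}, and its duty is its territory minus all earlier territories. Initially all candidates are {\em open}. A candidate stops being open when it receives a leader as its {\em guard} or when it is {\em dismissed}.

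\paragraph{Phase 1.} While there is a core $(m,Z)$ with $m$ open, make $m$ a {\em core leader} with territory $Z$, and make it the guard of all open candidates in $Z$.

\paragraph{Phase 2.} An open candidate $y$ is {\em clean} if every point of $X(y)$ outside the current territories is at distance less than $r$ from every open candidate in $N(y,b)$.

A {\em gap} at $y$ consists of a leader $u$ of level $t$ chosen earlier in this phase and two points $z,w\in P$, such that
\begin{enumerate}
\item[(G1)] $|uy|\ge t$, and each of $|uz|$, $|yz|$, $|yw|$ is at most $1.737$;
\item[(G2)] no current leader is within $0.001$ of $y$ or $z$;
\item[(G3)] every point of every unit set containing $z$ and $w$ is within $0.001$ of $y$, $z$, or $w$.
\end{enumerate}
While there are open candidates, choose one of the highest level, say $y$, preferring a clean one among those of that level.
\begin{itemize}
\item If there is a gap at $y$, pick one. Dismiss the open candidates within $0.001$ of $y$, and make $u$ the guard of the open candidates within $0.001$ of $z$.
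\item Otherwise make $y$ a {\em regular leader} with territory $X(y)$, and make it the guard of all open candidates in $N(y,b)$.
\end{itemize}

\paragraph{Phase 3.} While some point $y$ belongs to no duty, make $y$ a follower. Its duty consists of the points of $P\cap B(y,\rho)$ that belong to no earlier duty.

\medskip
The three phases take polynomial time. No later site is at distance less than $1.5$ from a leader, and followers are more than $\rho$ apart. The first two statements of Lemma~\ref{lem:sites} follow. We also record three consequences of the construction.
\begin{itemize}
\item Regular leaders are chosen in nonincreasing order of level. If a regular leader $u$ guards $p$, then $|up|<r$, $p\in X(u)$, and the level of $u$ is at least that of $p$.
\item If $(m,Z)$ is a core, then $m$ is guarded by a core leader. In particular, $m$ is not a regular leader.
\item If a gap $(u,z,w)$ at $y$ is used, then there is never a leader within $0.001$ of $y$ or $z$.
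\end{itemize}

\begin{lemma}\label{lem:leaders}
Let $E$ be a unit set.
\begin{enumerate}
\item[(a)] If $E$ contains a core leader with territory $Z$, then $E\setminus Z$ has diameter less than $1.5$.
\item[(b)] $E$ contains at most two leaders. If it contains two, then it lies in the union of their territories, and hence contains no follower.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $m$ be the leader and let $x,v\in E\setminus Z$. If both lie in the unit set $N(m,s)$, then $|xv|\le\rho$ by (C3). If neither does, use Lemma~\ref{lem:disk}(a). If exactly one does, use (C1) and Lemma~\ref{lem:disk}(b).

(b) Let $u$ and $y$ be the first two leaders in $E$, in this order. If $u$ is a core leader with territory $Z$, then $E\subseteq Z\cup N(y,1.5)$ by (a). Otherwise both are regular, and $E\subseteq N(u,b)\cup N(y,b)$ by Lemma~\ref{lem:disk}(a). In both cases the two territories cover $E$, and no candidate of $E$ is open after $y$ is chosen.
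\qed
\end{proof}

\section{Every Cluster Is Good or Removable}
\label{sec:correct}

Suppose for a contradiction that a cluster $C=P\cap D$ is neither good nor removable. Let $c$ be the center of $D$. For $p\in C$, let $\iso(p)$ be the distance from $p$ to the nearest center of another disk of $\calO$, minus $1$ (or $\infty$ if there is no other disk). Then $N(p,\iso(p))\subseteq C$. In particular, if $\iso(p)\ge\ell$ for some $\ell\in\{r,s,t\}$, then $p$ is a candidate of level at least $\ell$.

Call a site of $C$ {\em pure} if its duty lies in $C$. By Lemma~\ref{lem:disk}(c), a cluster is good if it has at most one site, or if it has exactly two sites and one of them is pure.

\subsection{Isolated Points}

\begin{lemma}\label{lem:witness}
If $\iso(p)<s$ for all $p\in C$, then $C$ contains a rigid pair $p_1,p_2$ with span $C$ such that $\iso(p_1),\iso(p_2)\ge r$.
\end{lemma}
\begin{proof}
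Assign each point of $C$ to the other disk of $\calO$ with the nearest center. Some disk $D'$, with center $c'$, does not absorb the set $Y$ assigned to it. So $B(c',R-1)$ and the disks $B(p,R)$, $p\in Y$, have no common point. The latter disks all contain $c$. By Helly's theorem, there are $p_1,p_2\in Y$ such that $D'\cup\{p_1,p_2\}$ is not coverable.

Let $a_i=|p_ic'|=1+\iso(p_i)<2.992$. Let the smallest disk containing $D'\cup\{p_1,p_2\}$ have center $o$ and radius $R'>R$. Any two of the three objects fit in a disk of radius $1.996$. Hence all three touch the boundary, and $o$ lies in the triangle of the contact points. Let $\psi_i$ be the angle between $p_i-o$ and $o-c'$. Then $\psi_1+\psi_2\le180^\circ$ and
$$|p_1p_2|=2R'\sin\frac{\psi_1+\psi_2}{2},\qquad a_i^2=R'^2+(R'-1)^2+2R'(R'-1)\cos\psi_i.$$
Since $|p_1p_2|\le2$, we have $\psi_1+\psi_2\le60^\circ+O(\eps)$, and consequently
\begin{equation}\label{eq:psi}
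a_i^2\ge5+4\cos\psi_i-O(\eps).
\end{equation}
From $a_i<2.992$ we get $\psi_i>8.87^\circ$ for both $i$. Hence $\psi_i<51.14^\circ$ for both $i$, and (\ref{eq:psi}) gives $a_i>2.74$. Thus $\iso(p_i)>r$.

Write $\iso(p_i)=2\cos\alpha_i$, where $5^\circ<\alpha_i<30^\circ$. Then $a_i^2=5+4\cos\alpha_i-4\sin^2\alpha_i$, so (\ref{eq:psi}) implies $\psi_i\ge\alpha_i$. Therefore
$$|p_1p_2|\ge2R\sin\frac{\alpha_1+\alpha_2}{2}>2\sin(\alpha_1+\alpha_2).$$
A foreign point is at distance at least $2\cos\alpha_i$ from $p_i$. By Lemma~\ref{lem:disk}(a), no unit disk contains $p_1$, $p_2$, and a foreign point. So the pair is rigid with span $C$.
\qed
\end{proof}

\begin{lemma}\label{lem:guard}
Every $p\in C$ with $\iso(p)\ge r$ is guarded by a regular leader that lies in $C$.
\end{lemma}
\begin{proof}
Suppose $p$ was dismissed because of a gap $(u,z,w)$ at $y$. Then $z,w\in N(p,r)\subseteq C$. By (G3), every site of $C$ is within $0.001$ of $y$, $z$, or $w$, and each of these three neighborhoods holds at most one site. There is no site near $z$, since that neighborhood has no leader and lies in the territory of $u$. A site near $y$ is a follower, and it is pure because its duty lies in $N(p,r)$. So $C$ is good, a contradiction.

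Suppose $p$ is guarded by a core leader with territory $Z$. By (C2), $Z\subseteq N(p,r)\subseteq C$, so this leader is a pure site of $C$. By (C3) and Lemma~\ref{lem:leaders}(b), $C$ has at most one other site. Again $C$ is good.

Thus the guard of $p$ is regular, and it lies in $N(p,r)\subseteq C$.
\qed
\end{proof}

\subsection{Clusters with Two Leaders}

In this subsection, suppose $C$ contains two leaders $u$ and $y$. By Lemma~\ref{lem:leaders}(b), they are its only sites. The set $C\cup\Delta(u)\cup\Delta(y)$ lies in $X(u)\cup X(y)$ and is not coverable. Let $\delta=\eps^{1/4}$.

\begin{lemma}\label{lem:tangent}
Suppose $D_u$ and $D_y$ have a common point $z$. Then the following hold.
\begin{enumerate}
\item[(a)] $|d_ud_y|>2-2\eps$, and $D_u\cap D_y$ has diameter $O(\sqrt\eps)$.
\item[(b)] There are foreign points $q\in X(u)$ and $w\in X(y)$ within $O(\sqrt\eps)$ of $2d_u-z$ and $2d_y-z$, respectively. Moreover, $y\notin D_u$, $u\notin D_y$, $|qy|>2$, and $|wu|>2$.
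\item[(c)] Some $p\in C$ has $|pz|\le\delta$ and $\iso(p)\ge t$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma~\ref{lem:two} gives (a) and the points $q$ and $w$. Since $|yw|<t$, we have $|yz|\ge\eta/2$, so $y\notin D_u$. Up to $O(\sqrt\eps)$, the two disks are tangent at $z$ and $qz$ is a diameter of $D_u$. Hence $|qy|^2\ge4+|yz|^2-O(\sqrt\eps)>4$, and $q$ is foreign. The claims for $u$ and $w$ are symmetric.

Let $D_1$ and $D_2$ be the owners of $q$ and $w$. They are distinct, as $|qw|>2$. Let $T=C\cap B(z,\delta)$. By Corollary~\ref{cor:absorb}, $D_1$ absorbs $(C\cap D_u)\setminus T$ and $D_2$ absorbs $(C\cap D_y)\setminus T$. Since $C$ is not removable, $T$ has a point $p$.

Suppose the center $c'$ of a disk $D'\in\calO\setminus\{D\}$ satisfies $|pc'|<3-\eta$. Then $D'$ absorbs $T$, so $C$ is removable unless $D'\in\{D_1,D_2\}$. Say $D'=D_1$. As $d_u$ is within $O(\delta)$ of the midpoint of $pq$, we get $|c'd_u|\le2-\eta/2+O(\delta)$. Then $D_1\cup D_u\cup T$ lies in a disk of radius $2-\eta/4+O(\delta)$, and $C$ is removable after all. Hence $\iso(p)\ge t$.
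\qed
\end{proof}

\begin{lemma}\label{lem:apart}
Suppose $Q=X(u)\setminus C$ and $K=C\setminus X(u)$ have diameter at most $\rho$, and $y\in K$. Then $|qv|\ge1.46$ for all $q\in Q$ and $v\in K$.
\end{lemma}
\begin{proof}
Suppose $|qv|<1.46$, and let $x=0.7v+0.3y\in D$. All points of $Q$ are within $1.46+1.3\rho<1.93$ of $x$. Since $v\in X(y)$, every point of $X(y)$ is within $2$ of $v$. It is also within $t$ of $y$, and hence within $2-0.3\eta$ of $x$. By Lemma~\ref{lem:disk}(c), $D\cup Q\cup X(y)$ is coverable, a contradiction.
\qed
\end{proof}

We now distinguish two cases according to the largest value of $\iso$ on $C$.

\subsection{The Case Where Some Point Has $\iso(p)\ge s$}

If $C$ has two leaders whose disks $D_u$ and $D_y$ meet, let $p$ be the point of Lemma~\ref{lem:tangent}(c). Otherwise let $p$ be any point of $C$ with $\iso(p)\ge s$. Let $u$ be the guard of $p$. It is a regular leader in $C$ of level at least $s$. Define
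$$Z=C\cap X(u),\qquad Q=X(u)\setminus C,\qquad K=C\setminus X(u).$$
Both $u$ and $p$ lie in $Z$. The points of $Q$ are at distance at least $s$ from $p$, and those of $K$ are at distance at least $s$ from $u$. So $Q$ and $K$ have diameter less than $0.356$. We also have:
\begin{equation}\label{eq:c3}
\text{if no unit set containing $Z$ meets both $Q$ and $K$, then $Z$ satisfies (C3).}
\end{equation}
Indeed, let $E\supseteq Z$ be a unit set. If $E$ misses $Q$, then $E\setminus Z$ is disjoint from $X(u)\supseteq N(u,s)$. If $E$ misses $K$, then $E\setminus Z$ is disjoint from $C\supseteq N(p,s)$. Lemma~\ref{lem:disk}(a) applies in both cases.

\subsubsection{Subcase 1: $u$ is the only leader of $C$.}
The set $K$ holds at most one follower. Since $C$ is not good, it holds exactly one, say $y$, and $\Delta(y)$ contains a foreign point $w$. The set $C\cup\Delta(u)\cup\Delta(y)$ lies in $D_u\cup B(y,\rho)$ and is not coverable. Hence $|d_uy|>2R-1-\rho>2.639$, and so $|d_uc|>1.639$. In particular, $Z\subseteq D\cap D_u$ has diameter less than $1.15$.

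Let $q\in Q$. By Lemma~\ref{lem:disk}(b), $q$ is within $0.18$ of $2d_u-p$, so $|qy|\ge2|d_uy|-|py|-0.18>3$. Thus $q$ is more than $2$ away from $w$ and from every point of $K$. By (\ref{eq:c3}), $Z$ satisfies (C3).

The owner of $w$ absorbs $K$, because $K\subseteq B(w,2\rho)$. The owner of $q$ is a different disk, so it does not absorb $Z$. By Corollary~\ref{cor:absorb}, $|qd_u|\ge1-O(\sqrt\eps)$, and $2d_u-q$ is within $1+O(\sqrt\eps)$ of $c$. The parallelogram law gives
$$|qc|^2\ge2|d_uc|^2+2-1-O(\sqrt\eps)>6.3.$$
Hence $|qu|\ge|qc|-1>1.5$ for every $q\in Q$, and $N(u,1.5)\subseteq Z$. So $(u,Z)$ is a core, although $u$ is a regular leader. This is a contradiction.

\subsubsection{Subcase 2: $C$ has a second leader $y$, at distance at least $b$ from all of $Z$.}
Then $y\in K$, and $Z$ has diameter less than $b$ by Lemma~\ref{lem:disk}(a). Take $c$ as the origin. Every $v\in K$ has $|v|\ge s-1$, so
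$$|py|^2-|pv|^2=|y|^2-|v|^2-2\langle p,y-v\rangle\le0.016+0.712.$$
Since $|py|^2\ge b^2>3.01$, we get $|pv|>1.5$. Therefore $N(p,1.5)\subseteq Z$.

If a unit set contained $p$, a point $q\in Q$, and a point $v\in K$, then Lemma~\ref{lem:disk}(b) would give $|qv|<1.46$, contrary to Lemma~\ref{lem:apart}. By (\ref{eq:c3}), $(p,Z)$ is a core. But the guard of $p$ is regular, a contradiction.

\subsubsection{Subcase 3: $C$ has a second leader $y$, and $N(y,b)$ meets $Z$.}
Now $X(u)$ meets $X(y)$, so Lemma~\ref{lem:tangent} applies and $p$ is the point given by it. In particular, $p$ and $u$ have level $t$, and $|py|<b+O(\delta)<1.736$. Moreover, $y\in K$ and $K$ has diameter at most $4\sqrt\eta<0.001$.

The point $p$ did not receive its guard through a gap. If it did, through a gap at $y_0$, then $y_0\in N(p,t)\subseteq C$ and $|uy_0|\ge t$. So $y_0\in K$, and the leader $y$ would be within $0.001$ of $y_0$. Hence $p$ was open when $u$ was chosen, and $|pu|<b$.

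Suppose $y$ is a core leader, with territory $Z_y$. We have $X(p)\subseteq C$, and $C\setminus Z_y$ has diameter less than $1.5$. So $p$ was clean when $u$ was chosen. Then $u$ was clean too, and $\Delta(u)\subseteq N(p,r)\subseteq C$. Thus $u$ is pure and $C$ is good, a contradiction.

So both leaders are regular. Exchange their names if necessary so that $u$ is the earlier one. We use only the following facts, which hold in either order: $u$ has level $t$, both $|pu|$ and $|py|$ are less than $1.736$, and $y\notin D_u$. Consequently $p\in X(u)$ and $|uy|\ge t$, and $C\setminus X(u)$ lies within $4\sqrt\eta$ of $y$. Let $w\in X(y)$ be the point of Lemma~\ref{lem:tangent}(b). Every foreign point of $X(y)$ is at distance at least $t$ from $p$, so it is within $O(\sqrt\eta)$ of $w$ by Lemma~\ref{lem:disk}(b). We claim:
\begin{quote}
$(*)$ If a unit disk $E$ contains $p$ and a foreign point $w'$ of $X(y)$, then every $v\in P\cap E$ is within $0.001$ of $p$, $y$, or $w$.
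\end{quote}
By Lemma~\ref{lem:disk}(b), the center of $E$ is within $O(\sqrt\eta)$ of $d_y$, and thus at distance at least $2-O(\sqrt\eta)$ from $d_u$. If $v\in X(u)$, then $v$ and $p$ both lie in $E\cap D_u$, so $|vp|=O(\eta^{1/4})$. If $v\in C\setminus X(u)$, then $|vy|\le4\sqrt\eta$. If $v$ is foreign, then $|vw'|\le4\sqrt\eta$ by Lemma~\ref{lem:disk}(a). This proves $(*)$.

Suppose $|yw|\le1.737$. We show that $(u,p,w)$ was a gap at $y$ when $y$ was chosen. Condition (G1) is clear, and (G3) follows from $(*)$. A leader violating (G2) would lie in $N(p,t)\subseteq C$. But the only earlier leader of $C$ is $u$, which is more than $0.2$ away from $p$ and from $y$. So $y$ could not have become a leader.

Hence $|yw|>1.737$, and all foreign points of $X(y)$ lie outside $N(y,b)$. If $y$ had level $r$, then $X(y)$ would be defined by a rigid pair in $N(y,b)\subseteq C$. Its span would contain both $C$ and $w$, contrary to $|uw|>2$. So $y$ has level at least $s$.

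Let $Z'=C\cap X(y)$, which contains $p$ and $N(y,1.5)$. Each point of $Z'$ lies in $D_u\cap D_y$ or within $4\sqrt\eta$ of $y$, so $Z'$ has diameter less than $r$. Let $E\supseteq Z'$ be a unit set. If $E$ has no foreign point of $X(y)$, then $E\setminus Z'$ is disjoint from $N(y,s)$ and has diameter less than $\rho$. Otherwise $(*)$ applies. The points of $P$ within $0.001$ of $p$ or $y$ belong to $N(p,t)\cap N(y,s)\subseteq Z'$, so $E\setminus Z'$ lies within $0.001$ of $w$. Thus $(y,Z')$ is a core, although $y$ is regular. This is a contradiction.

\subsection{The Case Where All Points Have $\iso(p)<s$}

Let $p_1,p_2$ be the rigid pair of Lemma~\ref{lem:witness}, and let $u$ and $y$ be their guards. By Lemma~\ref{lem:guard}, both are regular leaders in $C$.

Suppose $u=y$. The unit set $X(u)$ contains $p_1$ and $p_2$, so $X(u)\subseteq C$ and $u$ is pure. Also $C\cap N(u,s)\subseteq X(u)$. This is clear if $u$ has level at least $s$, and otherwise it holds because $p_1,p_2\in N(u,b)$. So $C\setminus X(u)$ has diameter less than $\rho$. Together with Lemma~\ref{lem:leaders}(b), this shows that $C$ has at most two sites, so it is good.

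Hence $u\ne y$, and we may assume that $u$ was chosen first.

Suppose $y$ has level $r$. When $y$ was chosen, $p_2$ was an open candidate of level $r$ in $N(y,b)$. We have $X(p_2)\subseteq C$: the span of any rigid pair in $N(p_2,b)\subseteq C$ is a unit set containing $C$, and therefore equals $C$. The points of $X(p_2)$ outside the territories and the open candidates in $N(p_2,b)$ all lie in $C\setminus N(u,b)$, which has diameter less than $b$. So $p_2$ was clean. Then $y$ was clean, $\Delta(y)\subseteq N(p_2,r)\subseteq C$, and $C$ is good.

Hence both leaders have level at least $s$. By Lemma~\ref{lem:tangent}(c), $D_u$ and $D_y$ are disjoint. So $Z=C\cap X(u)$ and $K=C\cap X(y)$ partition $C$, and both have diameter less than $0.356$ by Lemma~\ref{lem:disk}(a). Let $Q=X(u)\setminus C$, which is nonempty because $u$ is not pure. Call a disk of $\calO\setminus\{D\}$ {\em useful for $u$} if it absorbs $Z$ and meets some unit disk that contains $Z$ and a point of $Q$. Define {\em useful for $y$} symmetrically.

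\subsubsection{Some disk is useful for $u$.}
Suppose not, and let $E$ be any unit disk containing $Z$ and a point of $Q$. By Corollary~\ref{cor:absorb}, each foreign point of $E$ is, up to $O(\sqrt\eps)$, an endpoint of a diameter of $E$ whose other endpoint is in $Z$. So the foreign points of $E$ form a set of diameter less than $\rho$, and they are more than $1.5$ away from $u$. Taking $E=D_u$, we see that $Q$ has diameter less than $\rho$ and that $N(u,1.5)\subseteq Z$.

No such $E$ contains a point $v\in K$. Otherwise, as $|uv|\ge s$, Lemma~\ref{lem:disk}(b) would put $v$ at distance less than $1.46$ from a point of $Q$, contrary to Lemma~\ref{lem:apart}. So (C3) holds for the unit sets that meet $Q$. It holds for the others as well, since their points outside $Z$ are outside $N(u,s)$. Thus $(u,Z)$ is a core, a contradiction.

\subsubsection{The final contradiction.}
By symmetry, some disk is useful for $y$. A disk useful for $u$ and a different disk useful for $y$ would make $C$ removable. So there is exactly one useful disk $D'$, and it is useful for both leaders. Let $c'$ be its center. Then $C\subseteq B(c',3)$.

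Consider any $q\in Q$. If the owner of $q$ absorbs $Z$, then it is useful, so $q\in D'$. Otherwise Corollary~\ref{cor:absorb} shows that, up to $O(\sqrt\eps)$, the point $q$ and a point of $Z$ form a diameter of $D_u$.

Apply this alternative to a point $q\in Q$ that lies, together with $Z$, in a unit disk $E$ meeting $D'$. In the first case $D_u$ meets $D'$. In the second case the centers of $E$ and $D_u$ are $O(\delta)$ apart, by Lemma~\ref{lem:disk}(b). In both cases $|d_uc'|\le2+O(\delta)$.

Let $p_1^*=2d_u-p_1$. Since $|p_1c'|\ge2.74$, the parallelogram law gives
$$|p_1^*c'|^2=2|d_uc'|^2+2|p_1d_u|^2-|p_1c'|^2\le10-2.74^2+O(\delta)<1.58^2.$$
By the same alternative, every $q\in Q$ lies in $D'$ or within $\rho$ of $p_1^*$. So $|qc'|<2$, and of course $|qp_1|\le2$.

Let $o=0.49c'+0.51c$ and $o_1=0.49c'+0.51p_1$, so that $|oo_1|\le0.51$. For $q\in Q$,
$$|qo_1|^2=0.49|qc'|^2+0.51|qp_1|^2-0.2499|p_1c'|^2<1.46^2,$$
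and hence $|qo|<1.97$. By symmetry, the same bound holds for the foreign points of $X(y)$.

Finally, let $v\in C$. If $|cc'|\le2$, then $|vo|\le1+0.49\cdot2=1.98$. Otherwise
$$|vo|^2=0.49|vc'|^2+0.51|vc|^2-0.2499|cc'|^2\le4.41+0.51-0.9996=1.98^2.$$
Thus $C\cup X(u)\cup X(y)\subseteq B(o,1.98)$, and $C$ is good. This contradiction completes the proof of Lemma~\ref{lem:sites}, and with it the proof of Theorem~\ref{theo:main}.

\section{Uncertain Points}
\label{sec:uncertain}

Consider the unweighted planar version of the $k$-center problem of~\cite{WZ17}. Each uncertain point $P_i$ appears at location $p_{ij}$ with probability $f_{ij}$, and $\Ed(x,P_i)=\sum_jf_{ij}|xp_{ij}|$. We seek a set $S$ of at most $k$ centers minimizing $\max_i\min_{c\in S}\Ed(c,P_i)$. Let $\lambda^*$ be the minimum, let $\bar p_i=\sum_jf_{ij}p_{ij}$, and let $\tau=\max_i\Ed(\bar p_i,P_i)$ be the largest mean deviation.

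\begin{corollary}
In polynomial time, we can compute at most $k$ centers whose objective value is at most $(2-\eps)\lambda^*+\tau$.
\end{corollary}
\begin{proof}
Convexity and the triangle inequality give $|x\bar p_i|\le\Ed(x,P_i)\le|x\bar p_i|+\tau$ for every $x$. By the first inequality, the points $\bar p_i$ can be covered by $k$ disks of radius $\lambda^*$. Apply Theorem~\ref{theo:main} to these points and use the second inequality.
\qed
\end{proof}

This bound is below $2\lambda^*$ only when the uncertainty is small compared with the covering range. We do not know whether a ratio below $2$ is possible for arbitrary uncertain points, or for certain points in three dimensions, where the site graph need not be planar. The exact approximation threshold in the plane also remains open. Unless P$=$NP, it lies between $1.822$ and $2-\eps$.

\end{document}
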